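\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollaryx}[thmx]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\CP{\mathbb{CP}}
\def\rd{{\rm d}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ev}{ev}

\title{Symplectic fillings of Bourgeois contact manifolds}
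\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a five-dimensional Bourgeois contact manifold is strongly fillable if and only if the monodromy of the underlying open book is trivial. This settles the five-dimensional case of a question of Bowden--Gironella--Moreno. In every dimension, we show that a symplectically aspherical filling has the homology of the product of a page with the torus, for all local coefficients. If the page is simply connected of dimension at least six, it follows that the monodromy is smoothly trivial and that the filling is smoothly standard. The proofs use a count of holomorphic spheres that is determined by the contact boundary, lifted to the universal cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic problem in contact topology is to decide which contact manifolds bound symplectic manifolds. The answer depends on the boundary condition. Eliashberg \cite{Eli} found contact structures on $T^3$ that are weakly but not strongly fillable, and Massot--Niederkr\"uger--Wendl \cite{MNW} found such structures in dimension five. A natural testing ground in higher dimensions is a construction of Bourgeois \cite{Bou}. Starting from a contact manifold $(M,\xi)$ supported by an open book with page $\Sigma$ and monodromy $\phi$, it produces a contact structure on $M\times T^2$. We denote the result by $BO(\Sigma,\phi)$.

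These manifolds are always tight, by Bowden--Gironella--Moreno \cite{BGM} in dimension five and by Avdek--Zhou \cite{AZ} in general. They are weakly fillable whenever $(M,\xi)$ is \cite{MNW,LMN}. Lisi--Marinkovi\'c--Niederkr\"uger \cite{LMN} showed that $BO(\Sigma,\Id)$ is Stein fillable if $\Sigma$ is Weinstein. In the opposite direction, it was shown in \cite{BGM} that a symplectically aspherical filling, or any strong filling in dimension five, forces $H_*(\Sigma;\mathbb{Q})\to H_*(M;\mathbb{Q})$ to be injective. Homological obstructions of this kind were developed further in \cite{BGMZ}, where they lead to tight non-fillable spheres; see also \cite{Zho26} for an approach to non-fillability through symplectic field theory. The following question was raised in \cite{BGM}.

\begin{question}\label{q:main}
If $BO(\Sigma,\phi)$ is strongly fillable, must $\phi$ be trivial, at least smoothly?
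\end{question}

Our starting point is an idea of Zhou \cite{Zho21}. He considered holomorphic planes with a point constraint in a filling, and moved the constraint to the boundary. Under an index condition the resulting structure map does not depend on the filling, so the boundary determines which of its cohomology classes must extend to the interior. In \cite[\S 3.3]{Zho21} this is lifted to covering spaces, for fillings that are assumed to be injective on the fundamental group. We use the same principle in the universal cover in order to \emph{prove} injectivity on the fundamental group of a page. This detects monodromies that homology cannot see.

\subsection{Fillability in dimension five}
Our first theorem answers Question \ref{q:main} when the page is a surface.

\begin{thmx}\label{thm:A}
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary. The following are equivalent.
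\begin{enumerate}
\item $BO(\Sigma,\phi)$ is strongly fillable.
\item $BO(\Sigma,\phi)$ is Stein fillable.
\item $\phi$ is isotopic to the identity relative to $\partial\Sigma$.
\end{enumerate}
\end{thmx}

The new implication is $(1)\Rightarrow(3)$. It makes no assumption on the filling, which may contain holomorphic spheres and have any first Chern class and fundamental group.

\begin{corollaryx}\label{cor:B}
Let $(M,\xi)$ be a closed connected contact $3$-manifold other than the standard $\#^k(S^1\times S^2)$, $k\ge 0$. Then no Bourgeois manifold associated to $(M,\xi)$ is strongly fillable. If $(M,\xi)$ is weakly fillable, all of them are weakly but not strongly fillable.
\end{corollaryx}

\begin{example}
Suppose $\partial \Sigma$ is connected and $\phi$ lies in the Torelli group. Then $H_*(\Sigma;\Z)\to H_*(M;\Z)$ is injective, so the homological obstruction vanishes. By Theorem \ref{thm:A}, $BO(\Sigma,\phi)$ has no strong filling unless $\phi$ is trivial. The simplest case is the boundary twist on a torus with one hole.
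\end{example}

\subsection{Aspherical fillings and the monodromy}
A strong filling $(W,\omega)$ is \emph{symplectically aspherical} if $\omega$ vanishes on $\pi_2(W)$. Liouville fillings are examples. For such fillings we obtain results in all dimensions.

\begin{thmx}\label{thm:C}
Let $W$ be a symplectically aspherical filling of $BO(\Sigma,\phi)$, where $\dim\Sigma\ge 2$, and let $\pi=\pi_1(\Sigma)$.
\begin{enumerate}
\item\label{C1} The inclusion $\Sigma\times T^2\to W$ induces an isomorphism on homology with coefficients in any local system on $W$.
\item\label{C2} If $\pi$ has no non-trivial perfect subgroup, then this inclusion is a homotopy equivalence, and $\phi$ is homotopic to the identity relative to $\partial\Sigma$.
\item\label{C3} If in addition the Whitehead group $\Wh(\pi\times\Z^2)$ vanishes, then $W$ is diffeomorphic to $\Sigma\times\D^2\times T^2$ with corners rounded, and $\phi$ is smoothly pseudo-isotopic to the identity relative to $\partial \Sigma$.
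\end{enumerate}
\end{thmx}

Both conditions on $\pi$ hold if $\pi$ is trivial, free abelian or free \cite{BHS,Wal}. Combining Theorem \ref{thm:C} with Cerf's theorem \cite{Cer}, we get the smooth form of Question \ref{q:main} for aspherical fillings and simply connected pages.

\begin{corollaryx}\label{cor:D}
Let $\Sigma$ be simply connected of dimension at least $6$. If $BO(\Sigma,\phi)$ has a symplectically aspherical filling, then $\phi$ is smoothly isotopic to the identity relative to $\partial\Sigma$.
\end{corollaryx}

\begin{example}
Let $\tau$ be the Dehn twist on $D^*S^k$, with $k$ even and $k\ne 2,6$. The homological variation of $\tau^2$ is zero, but $\tau^2$ is not smoothly trivial \cite{KRW}. Hence $BO(D^*S^k,\tau^2)$ has no Liouville filling.
\end{example}

\begin{remark}
For $\phi=\Id$, the statement about $W$ overlaps with the uniqueness theorems of \cite{BGM} and of Geiges--Kwon--Zehmisch \cite{GKZ}. The main point here is the conclusion about $\phi$. We do not settle Question \ref{q:main} for arbitrary strong fillings in dimensions above five. Nor do we decide whether $\phi$ must be symplectically trivial in those dimensions. For instance, our results say nothing about the fillability of $BO(D^*S^2,\tau^2)$.
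\end{remark}

\subsection{Fundamental groups of fillings}
Both theorems rest on a statement about circle-invariant contact structures. Let $N$ be a closed connected manifold, and let
\begin{equation}\label{eqn:invariant}
\alpha=\beta+f\,\rd q,\qquad \beta\in\Omega^1(N),\quad f\in C^\infty(N),
\end{equation}
be a contact form on $Y=N\times S^1_q$. We write $\Gamma=f^{-1}(0)$ and $N_\pm=\{\pm f\ge 0\}$.

\begin{thmx}\label{thm:E}
Suppose that $\Gamma$ is non-empty and connected, and that $\pi_1(\Gamma)\to\pi_1(N_+)$ is surjective. Let $W$ be a strong filling of $Y$ of dimension $2n\ge 6$. Assume that $n=3$ or that $W$ is symplectically aspherical. Then the kernel of $\pi_1(N_+)\to\pi_1(W)$ is contained in a normal subgroup $K\subset\pi_1(N_+)$ with $\Hom(K,\Z)=0$.
\end{thmx}

For a five-dimensional Bourgeois manifold, $\pi_1(N_+)$ is the product of a free group with $\Z$, so $K$ must be trivial.

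\begin{remark}
The counts in \cite{Zho21} are made in symplectic cohomology, and they are localized at the boundary by neck-stretching. We count spheres in a partial compactification instead. A maximum principle then replaces neck-stretching, and no index condition is needed. The compactification is the one used in \cite{BGM}, which goes back to \cite{MNW}; we give a direct construction by symplectic cuts. The degree argument in \S\ref{s4} is in the tradition of Eliashberg--Floer--McDuff \cite{McD}. Its combination with covering spaces and the $s$-cobordism theorem follows Barth--Geiges--Zehmisch \cite{BGZ}.
\end{remark}

\subsection*{Organization of the paper}
In \S\ref{s2}, we construct the partial compactification and study its holomorphic spheres. In \S\ref{s3}, we pass to the universal cover and prove Theorems \ref{thm:E} and \ref{thm:A}. In \S\ref{s4}, we treat aspherical fillings and prove Theorem \ref{thm:C}.

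\section{Caps and holomorphic spheres}\label{s2}
All fillings are compact and connected, and $2n\ge 6$ denotes their dimension.

\subsection{Bourgeois manifolds}\label{ss:BO}
Let $M$ be a closed connected manifold with an open book $(B,\theta)$. We describe the open book by a map $\Phi=(\Phi_1,\Phi_2):M\to\R^2$ that has $0$ as a regular value, with $B=\Phi^{-1}(0)$ and $\theta=\arg\Phi$. For a contact form $\alpha_M$ adapted to the open book and a suitable choice of $\Phi$, the form
$$\alpha=\alpha_M+\Phi_1\rd q_1-\Phi_2\rd q_2$$
is a contact form on $M\times T^2$ \cite{Bou}. This defines $BO(\Sigma,\phi)$. Its dependence only on the contact open book is discussed in \cite{LMN,BGM}.

We identify $\Sigma$ with the closure of $\theta^{-1}(0)$, so that $\partial\Sigma=B$. Choose a vector field on $M$ that lifts $\partial_\theta$ and is a rotation near $B$. Its flow gives maps
\begin{equation}\label{eqn:sweep}
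h_t:\Sigma\to M,\quad t\in[0,2\pi],\qquad h_0=\Id_\Sigma,\quad h_{2\pi}=\phi,\quad h_t|_B=\Id_B.
\end{equation}

The form $\alpha$ can be written as in \eqref{eqn:invariant} in two ways:
\begin{equation}\label{eqn:two}
(N,q,f)=(M\times S^1_{q_1},\,q_2,\,-\Phi_2)\qquad\text{or}\qquad (N,q,f)=(M\times S^1_{q_2},\,q_1,\,\Phi_1).
\end{equation}
In either case $N_+=M_+\times S^1$, where $M_+$ is the union of the closed pages over a half-circle. The manifold $\Gamma$ is the product of $S^1$ with the union of the two extreme pages. It is connected, and the product of one of these pages with $S^1$ is a deformation retract of $N_+$. Hence the hypotheses of Theorem \ref{thm:E} on $\Gamma$ hold, and $\pi_1(N_+)=\pi_1(\Sigma)\times\Z$.

\subsection{The cap}\label{ss:cap}
From now on $Y=N\times S^1$ is as in Theorem \ref{thm:E}. On the symplectization $SY=(0,\infty)_s\times Y$ we have
$$\omega=\rd(s\alpha)=\rd(s\beta)+\rd p\wedge\rd q,\qquad p:=sf.$$
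Thus $\iota_{\partial_q}\omega=-\rd p$, and $p$ is a moment map for the free circle action. In particular $p$ has no critical points, so $0$ is a regular value of $f$. The reduced space at level $0$ is $((0,\infty)\times\Gamma,\rd(s\beta_\Gamma))$, where $\beta_\Gamma=\beta|_\Gamma$. Hence $\beta_\Gamma$ is a contact form. The reduced space at a level $\pm R\neq 0$, $R>0$, is $\Int N_\pm$ with the exact form $R\,\rd(\beta/|f|)$. The next lemma is the usual normal form near the dividing set, compare \cite{DG}.

\begin{lemma}\label{lemma:normal}
For small $\delta>0$ there is a symplectic embedding
$$\Psi:\Big(\{(r,y,p,q)\in(0,\infty)\times\Gamma\times\R\times S^1 : |p|<\delta r\},\ \rd(r\beta_\Gamma)+\rd p\wedge \rd q\Big)\longrightarrow SY$$
that preserves the functions $p$ and $q$ and is the inclusion on $\{p=0\}$. Its image contains $\{|f|<\eta\}$ for some $\eta>0$, and $r/2\le s\le 2r$ on the image.
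\end{lemma}
\begin{proof}
Define a vector field $v$ on $SY$ by $\iota_v\omega=\rd q$. It is symplectic and satisfies $\rd p(v)=1$ and $\rd q(v)=0$. Let $v^t$ be its flow. If $m_c$ multiplies $s$ by $c$, then $m_c^*\omega=c\,\omega$, and hence $v^{ct}\circ m_c=m_c\circ v^t$. Since $\Gamma$ is compact, $\Psi(r,y,p,q):=v^p(r,y,q)$ is defined for $|p|<\delta r$ when $\delta$ is small. It preserves $p$ and $q$, and is therefore injective. The form $\Psi^*\omega$ restricts to $\rd(r\beta_\Gamma)$ on each level of $p$, and its contraction with $\partial_p$ is $\rd q$. This identifies $\Psi^*\omega$. The image is open, invariant under $m_c$, and contains $\{f=0\}$. The remaining claims follow by compactness, after decreasing $\delta$.
\end{proof}

Let $W$ be a strong filling of $Y$. After adding a collar and rescaling, we may assume that its completion is $W\cup([1,\infty)\times Y)$, with $\omega=\rd(s\alpha)$ on the end. Fix $R>\max|f|$. The hypersurfaces $\{p=\pm R\}$ lie in $\{s>1\}$, where the circle action is defined. We apply the symplectic cut \cite{Ler} along both of them. That is, we take
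$$W\cup\{s\ge 1,\ |p|\le R\}$$
and collapse the circle orbits in its boundary. The result is a non-compact symplectic manifold $(X,\omega)$ without boundary. The collapsed boundary consists of two properly embedded symplectic hypersurfaces $V_\pm\cong\Int N_\pm$, on which $\omega$ is exact. We put
$$X^\circ=X\setminus(V_+\cup V_-),\qquad T=\{s>1,\ 0<p<R\}\subset X^\circ .$$

\begin{proposition}\label{prop:cap}
The manifold $X$ has the following properties.
\begin{enumerate}
\item\label{cap1} $X^\circ$ deformation retracts onto $W$. The meridians of $V_\pm$ are freely homotopic in $X^\circ$ to the circle orbits of $Y$, up to orientation. The inclusion $V_+\to X$ is homotopic to $\Int N_+\times\{0\}\subset W\subset X$.
\item\label{cap2} $T\cup V_+$ is an open neighborhood of $V_+$. The projection $T\to N_+\times S^1$ is a homotopy equivalence, and it is homotopic in $X^\circ$ to the inclusion of $T$.
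\item\label{cap3} For large $r_0$, the map $\Psi$ identifies a closed subset $\overline E\subset X$ symplectically with
$$\big([r_0,\infty)\times\Gamma\times S^2,\ \rd(r\beta_\Gamma)+\omega_{S^2}\big).$$
The complement of $E=\{r>r_0\}$ is compact. The sets $V_\pm\cap\overline E$ correspond to the two poles of $S^2$.
\item\label{cap4} For $r_1>r_0$ and $0<p_1\le R$, the map $\Gamma\times S^1\to N_+\times S^1$ obtained by projecting $\Psi(r_1,\cdot,p_1,\cdot)$ to $Y$ is homotopic to the inclusion.
\end{enumerate}
\end{proposition}
\begin{proof}
The homotopies in \eqref{cap1} and \eqref{cap2} are obtained by decreasing $s$. Note that the fiber of $T$ over $(x,q)\in \Int N_+\times S^1$ is the non-empty interval $1<s<R/f(x)$. For \eqref{cap3}, take $r_0>\max(2,R/\delta)$, and let $S^2$ be the cut of $[-R,R]\times S^1$ along its boundary. A point of $X$ with $s$ large has $|f|\le R/s<\eta$. It therefore lies in the image of $\Psi$, with $r\ge s/2>r_0$. So $X\setminus E$ is compact. The homotopy in \eqref{cap4} is obtained by decreasing $p_1$ to $0$.
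\end{proof}

\subsection{Moduli spaces}\label{ss:moduli}
We identify $S^2$ with $\CP^1$, compatibly with rotations, so that $V_+$ corresponds to $0$ and $V_-$ to $\infty$. The spheres $\{(r,y)\}\times S^2\subset \overline E$ are called \emph{fibers}. Their class $A\in H_2(X;\Z)$ satisfies
$$c_1(A)=2,\qquad A\cdot V_+=A\cdot V_-=1.$$
We use $\omega$-compatible almost complex structures $J$ for which $V_\pm$ are complex. On $\overline E$, we require $J$ to be the product of a cylindrical structure on the symplectization of $\Gamma$ with the complex structure of $\CP^1$. Put
$$U=X\setminus(\overline E\cup V_+\cup V_-).$$

A non-constant $J$-holomorphic sphere cannot lie in $V_\pm$, by exactness. Hence it meets $V_\pm$ in finitely many points, each of which counts positively, and counts as $1$ exactly when it is transverse \cite[Proposition 7.1]{CM}. All stable maps below have genus zero.

\begin{lemma}\label{lemma:curves}
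\begin{enumerate}
\item\label{curves1} A non-constant $J$-holomorphic sphere that meets $E$, or is disjoint from $U$, is a cover of a fiber. If it is a component of a stable map in class $A$, then it is a fiber, and it is the only non-constant component.
\item\label{curves2} Suppose $W$ is symplectically aspherical. Then a stable map in class $A$ has either one non-constant component, or exactly two, $u_+$ and $u_-$, with $u_\pm\cdot V_\pm=1$ and $u_\pm\cdot V_\mp=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $r\circ u$ is subharmonic on $u^{-1}(E)$. If this set is non-empty, then $r\circ u$ attains a maximum on it. By the strong maximum principle, $u$ lies in a level set of $r$. If $u$ is disjoint from $U$, then all but finitely many of its points lie in the closed set $\overline E$, and hence all of them do. In both cases $u$ projects to a holomorphic sphere in the symplectization of $\Gamma$. This projection is constant by Stokes' theorem, so $u$ covers a fiber. Its area is at least $\omega(A)$, which proves the rest of \eqref{curves1}.

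In \eqref{curves2}, $\omega$ vanishes on $\pi_2(X^\circ)$ by Proposition \ref{prop:cap}\eqref{cap1}. So every non-constant component meets $V_+$ or $V_-$. The claim follows from positivity of intersections and $A\cdot V_\pm=1$.
\end{proof}

In particular, every stable map in class $A$ either has a fiber as its image or lies in the compact set $X\setminus E$. So Gromov compactness holds for stable maps in class $A$ that meet a given compact set.

The fibers are regular, because the linearized operator is the sum of the standard $\overline\partial$-operators on $T\CP^1$ and on a trivial bundle. All other simple spheres meet $U$. We choose $J$ generically in $U$, keeping it fixed elsewhere. Then the simple stable maps whose non-constant components meet $U$, with $k$ marked points, $e$ nodes and total class $A'$, form manifolds of dimension
\begin{equation}\label{eqn:dim}
2n+2c_1(A')+2k-6-2e.
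\end{equation}
This is \cite[Theorem 6.2.6]{MS}; see \cite[Remark 3.2.3]{MS} and \cite[Chapter 4]{Wen} for perturbations supported in a given open set.

Let $\cM_k$ be the space of $J$-holomorphic spheres in class $A$ with $k$ distinct marked points, modulo reparametrization. These spheres are simple, since $A\cdot V_+=1$. Hence $\cM_k$ is an oriented manifold of dimension $2n-2+2k$. Let $\overline\cM_k$ be the corresponding space of stable maps, with evaluation map $\ev:\overline\cM_k\to X^k$.

\begin{proposition}\label{prop:limit}
Suppose that $n=3$ or that $W$ is symplectically aspherical. Then $\ev(\overline\cM_2\setminus\cM_2)$ is covered by the images of countably many smooth maps from manifolds of dimension at most $2n$.
\end{proposition}
\begin{proof}
We follow the proof of \cite[Theorem 6.6.1]{MS}. Suppose first that the stable map has only one non-constant component. Then both marked points lie on a constant component, and the value of $\ev$ lies in the diagonal of $X\times X$, which has dimension $2n$.

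Otherwise all non-constant components meet $U$, by Lemma \ref{lemma:curves}\eqref{curves1}. If $W$ is aspherical, then Lemma \ref{lemma:curves}\eqref{curves2} shows that the stable map is simple. It has $e\ge1$, so \eqref{eqn:dim} is at most $2n$.

Let $n=3$. By \cite[Proposition 6.1.2]{MS}, there is a simple stable map with the same image and the same value of $\ev$, whose non-constant components have classes $A_i$ with $A=\sum m_iA_i$ and $m_i\ge 1$. Here $\sum m_i\ge 2$. Since $A\cdot V_+=1$, there are at least two such components, so $e\ge 1$. Simple spheres in class $A_i$ form a manifold of dimension $2c_1(A_i)$, hence $c_1(A_i)\ge0$. Therefore $\sum c_1(A_i)\le c_1(A)=2$, and \eqref{eqn:dim} is again at most $2n$.
\end{proof}

\section{Covering spaces and the fundamental group}\label{s3}

\subsection{Spheres in the universal cover}
Let $\widetilde X$ be the universal cover of $X$, with the lifted almost complex structure and metric. Stable maps have simply connected domains, so they lift to $\widetilde X$. Let $\widetilde\cM_2$ be the space of lifts of elements of $\cM_2$. It is a covering space of $\cM_2$, and thus an oriented manifold of dimension $2n+2$. It has an evaluation map $\widetilde\ev$ to $\widetilde X\times\widetilde X$.

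\begin{lemma}\label{lemma:bounded}
The lifts of stable maps in class $A$ that meet a given compact subset of $\widetilde X$ all lie in a common compact subset.
\end{lemma}
\begin{proof}
The metric is complete, so it suffices to bound the diameter of a lift. This is clear for fibers. The other lifts are connected closed holomorphic curves of area $\omega(A)$ that lie over the compact set $X\setminus E$. The monotonicity lemma holds there with uniform constants. It bounds the number of disjoint balls of a fixed small radius centered on such a curve, and hence its diameter.
\end{proof}

The next proposition is the main step. We count spheres that meet a hypersurface of a cover of $V_+$ and also meet a loop. If the loop lies in the end, the count is independent of $W$. If the loop bounds a disk, the count is zero.

\begin{proposition}\label{prop:kernel}
Under the assumptions of Theorem \ref{thm:E}, the group $K=\ker(\pi_1(V_+)\to\pi_1(X))$ satisfies $\Hom(K,\Z)=0$.
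\end{proposition}
\begin{proof}
Let $\widetilde V$ be a component of the preimage of $V_+$ in $\widetilde X$. It is a properly embedded submanifold with fundamental group $K$. Take $\zeta\in\Hom(K,\Z)=H^1(\widetilde V;\Z)$ and a loop $c$ in $\widetilde V$. We must show that $\zeta(c)=0$.

\smallskip\noindent\emph{The constraints.} Represent $\zeta$ by a smooth map $\widetilde V\to S^1$, and let $Z$ be a regular level set. Then $Z$ is an oriented, properly embedded submanifold of $\widetilde X$ of dimension $2n-3$. Its intersection number with $c$ inside $\widetilde V$ is $\pm\zeta(c)$.

The map $\pi_1(\Gamma)\to\pi_1(N_+)$ is surjective. By Proposition \ref{prop:cap}\eqref{cap4}, the projection of $c$ is therefore homotopic in $V_+$ to a loop in $\{r_1\}\times\Gamma\times\{0\}$, where $r_1>r_0$. Lifting this homotopy, we may assume that $c$ lies over this set. Each point $c(t)$ then lies on a lifted fiber $F_t$, and $c(t)$ is the only point of $F_t$ over $V_+$. Thus the $3$-cycle $F=\bigcup_tF_t$ satisfies
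\begin{equation}\label{eqn:boundarycount}
F\cdot Z=\pm\zeta(c)\quad\text{in }\widetilde X.
\end{equation}
Let $c'(t)\in F_t$ be the point with coordinate $1\in\CP^1$. The loop $c'$ is disjoint from $Z$. Since $\widetilde X$ is simply connected, there is a smooth map $\sigma:\D^2\to\widetilde X$ with boundary $c'$.

\smallskip\noindent\emph{The cobordism.} Consider
$$\cN=\{(u,z,w)\in\widetilde\cM_2\times Z\times\D^2 : \widetilde\ev(u)=(z,\sigma(w))\}.$$
By Lemma \ref{lemma:bounded}, all lifted stable maps in class $A$ that pass near $\sigma(\D^2)$ lie in a compact set. So only a compact part of $Z$ is relevant. We move $Z$ and $\sigma$ by two small, compactly supported diffeomorphisms of $\widetilde X$, chosen independently. By Sard's theorem, we can make both $Z\times\sigma$ and $Z\times\sigma|_{\partial \D^2}$ transverse to $\widetilde\ev$. We can also make them transverse to all lifts of the maps in Proposition \ref{prop:limit}. Then $\cN$ is an oriented manifold with boundary, of dimension
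$$(2n+2)+(2n-3)+2-4n=1.$$
The same count with $2n$ in place of $2n+2$ gives $-1$. Hence $Z\times\sigma(\D^2)$ is disjoint from the preimage of $\ev(\overline\cM_2\setminus\cM_2)$.

By Lemma \ref{lemma:bounded} and Gromov compactness, any sequence in $\cN$ has a subsequence converging to a lifted stable map. Its marked points lie on the closed sets $Z$ and $\sigma(\D^2)$. By the previous paragraph, the limit belongs to $\widetilde\cM_2$. Hence $\cN$ is compact, and the signed count of $\partial\cN$ is zero.

\smallskip\noindent\emph{The boundary.} The perturbed loop $\sigma|_{\partial\D^2}$ still lies over $E$ and is disjoint from $Z$. By Lemma \ref{lemma:curves}\eqref{curves1}, the only lifted sphere in class $A$ through a point of this loop is the lifted fiber. So $\partial\cN$ is the set of intersections of $Z$ with the $3$-cycle swept out by these fibers, which is a small perturbation of $F$. The fibers form a connected regular family, so they are oriented coherently. Therefore the signed count of $\partial\cN$ is $\pm F\cdot Z$. By \eqref{eqn:boundarycount}, we get $\zeta(c)=0$.
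\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
By Proposition \ref{prop:cap}\eqref{cap1}, the map $\pi_1(N_+)=\pi_1(V_+)\to\pi_1(X)$ factors through $\pi_1(W)$. So the group $K$ of Proposition \ref{prop:kernel} contains the kernel of $\pi_1(N_+)\to\pi_1(W)$.
\end{proof}

\subsection{Triviality of the monodromy}
We now specialize to Bourgeois manifolds.

\begin{corollaryx}\label{cor:F}
Let $W$ be a strong filling of $BO(\Sigma,\phi)$. Suppose that $\dim\Sigma=2$ or that $W$ is symplectically aspherical. Then neither circle factor of $T^2$ is contractible in $W$. If $\dim \Sigma=2$, then $\pi_1(\Sigma)\to\pi_1(W)$ is injective.
\end{corollaryx}
\begin{proof}
Apply Theorem \ref{thm:E} to either presentation in \eqref{eqn:two}. We get a subgroup $K\subset\pi_1(\Sigma)\times\Z$ with $\Hom(K,\Z)=0$. Its projection to $\Z$ must vanish. Hence the circle factor of $N$ does not lie in $K$, and it is not contractible in $W$. The two presentations account for the two circles.

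We have also shown that $K\subset\pi_1(\Sigma)$. If $\Sigma$ is a surface, then $K$ is a subgroup of a free group, so it is free. As $\Hom(K,\Z)=0$, it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The implication $(3)\Rightarrow(2)$ is proved in \cite{LMN}, and $(2)\Rightarrow(1)$ is clear. Assume that $W$ is a strong filling. By Corollary \ref{cor:F}, the composition $\pi_1(\Sigma)\to\pi_1(M)\to\pi_1(W)$ is injective. Hence so is $\pi_1(\Sigma)\to\pi_1(M)$.

Let $a$ be a properly embedded arc in $\Sigma$. By \eqref{eqn:sweep}, the arcs $h_t\circ a$ form a homotopy in $M$ from $a$ to $\phi\circ a$ with fixed endpoints. So the loop in $\Sigma$ formed by $a$ and $\phi\circ a$ is contractible in $M$, and therefore in $\Sigma$. Thus $\phi$ fixes every such arc up to homotopy relative to its endpoints. We apply this to a system of disjoint arcs that cuts $\Sigma$ into a disk. The Alexander method \cite[\S 2.3]{FM} then shows that $\phi$ is isotopic to the identity relative to $\partial\Sigma$.
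\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
An open book with trivial monodromy supports the standard contact structure on $\#^k(S^1\times S^2)$, where $k=b_1(\Sigma)$. So the first claim follows from Theorem \ref{thm:A}. The second follows because the Bourgeois construction preserves weak fillability \cite{MNW,LMN}.
\end{proof}

\section{Aspherical fillings}\label{s4}
In this section, $W$ is a symplectically aspherical filling of $BO(\Sigma,\phi)$. We build $X$ from the first presentation in \eqref{eqn:two}, so that $q=q_2$ and $\Sigma\times S^1\subset\Gamma$.

\subsection{Homology with local coefficients}
We first rule out bubbling.

\begin{proposition}\label{prop:proper}
The map $\ev:\cM_1\to X$ is proper, and it is a diffeomorphism over $E$.
\end{proposition}
\begin{proof}
Suppose that a stable map in class $A$ has two non-constant components. By Lemma \ref{lemma:curves}\eqref{curves2}, one of them meets $V_+$ once and transversely, and is disjoint from $V_-$. Removing a small disk from this component gives a null-homotopy in $X^\circ$ of a meridian of $V_+$. By Proposition \ref{prop:cap}\eqref{cap1}, the $q_2$-circle is then contractible in $W$. This contradicts Corollary \ref{cor:F}.

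So there is only one non-constant component. With one marked point, stability excludes constant components. Hence $\overline\cM_1=\cM_1$, and properness follows from Gromov compactness. The second claim follows from Lemma \ref{lemma:curves}\eqref{curves1}.
\end{proof}

\begin{proposition}\label{prop:acyclic}
For every local system $\cL$ on $W$, the map $H_*(\Sigma\times T^2;\cL)\to H_*(W;\cL)$ is an isomorphism.
\end{proposition}
\begin{proof}
Fix $r_1>r_0$. Define
$$\iota:\Sigma\times T^2\to T\cap E,\qquad \iota(y,q)=\Psi(r_1,y,R/2,q),\quad y\in\Sigma\times S^1\subset\Gamma,$$
and let $i:T\to X^\circ$ be the inclusion. By Proposition \ref{prop:cap}, the map $\iota:\Sigma\times T^2\to T$ is a homotopy equivalence. Moreover, $i\circ\iota$ is homotopic to the inclusion $\Sigma\times T^2\subset W\subset X^\circ$. We extend $\cL$ to $X^\circ$. It suffices to show that $i_*$ is surjective and that $(i\circ\iota)_*$ is injective.

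Let $E^\circ=E\cap X^\circ$, which is connected. Let $\cU$ be the component of $\ev^{-1}(X^\circ)\subset\cM_1$ that contains $\ev^{-1}(E^\circ)$. By Proposition \ref{prop:proper}, $\ev:\cU\to X^\circ$ is a proper map of oriented $2n$-manifolds, and it is a diffeomorphism over $E^\circ$. We orient $\cU$ so that the degree is one. Poincar\'e duality and pull-back in compactly supported cohomology define a map
$$\ev^!:H_*(X^\circ;\cL)\to H_*(\cU;\ev^*\cL),\qquad \ev_*\circ\ev^!=\Id.$$
This map is compatible with inclusions of open sets. Hence it agrees with $(\ev^{-1})_*$ on classes that come from $E^\circ$.

Every sphere in class $A$ meets each of $V_\pm$ exactly once, transversely. So an element of $\cU$ has a unique parametrization $u$ with $u(0)\in V_+$, $u(\infty)\in V_-$ and marked point $1$. This parametrization depends continuously on the element, and $u(t)\in X^\circ$ for $0<t\le1$. Since $T\cup V_+$ is a neighborhood of $V_+$, a partition of unity gives a continuous function $\epsilon:\cU\to(0,1]$ with $u((0,\epsilon(u)])\subset T$. Define
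$$g:\cU\to T,\qquad g(u)=u(\epsilon(u)).$$
Moving $t$ from $1$ to $\epsilon(u)$ gives a homotopy from $\ev$ to $i\circ g$. We use it to identify $\ev^*\cL$ with $g^*i^*\cL$. Then $i_*\circ g_*\circ\ev^!=\Id$, so $i_*$ is surjective.

For injectivity, put $\iota'=\ev^{-1}\circ\,\iota:\Sigma\times T^2\to\cU$. Since $\iota$ maps into $E^\circ$, we have
$$g_*\circ\ev^!\circ(i\circ\iota)_*=g_*\circ\iota'_*.$$
The spheres in the image of $\iota'$ are fibers. On such a fiber, the path $u(t)$, $0<t\le 1$, runs from the level $p=R/2$ towards the pole $p=R$, and so it stays in $T$. Hence $g\circ\iota'$ is homotopic to $\iota$ inside $T$. Therefore $g_*\circ\iota'_*$ is induced by a homotopy equivalence and an isomorphism of local systems. It is thus an isomorphism, and $(i\circ\iota)_*$ is injective.
\end{proof}

\subsection{Diffeomorphism type}
To pass from $\phi\times\Id_{T^2}$ to $\phi$, we use the following standard consequence of the $s$-cobordism theorem.

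\begin{lemma}\label{lemma:split}
Let $Q$ be a compact connected manifold with connected boundary and $\dim Q\ge5$. Suppose that $\pi_1(\partial Q)\to\pi_1(Q)$ is surjective and that $\Wh(\pi_1(Q))=0$. Let $\psi$ be a diffeomorphism of $\partial Q$. If $\psi\times\Id$ extends to a diffeomorphism of $Q\times S^1$, then $\psi$ extends to a diffeomorphism of $Q$.
\end{lemma}
\begin{proof}
Let $G$ be the extension of $\psi\times \Id$. It preserves the homomorphism $\pi_1(Q\times S^1)\to\pi_1(S^1)$, because it does so on the boundary. Hence it lifts to a diffeomorphism $\widetilde G$ of $Q\times\R$, equal to $\psi\times\Id$ on $\partial Q\times\R$.

For large $L$, the hypersurfaces $Q\times\{-L\}$ and $Q'=\widetilde G(Q\times\{0\})$ are disjoint. They bound a compact cobordism $C$ with side boundary $\partial Q\times[-L,0]$. The complement of $C$ consists of two product ends, so $C\to Q\times\R$ is a homotopy equivalence. The same holds for the inclusions of the two hypersurfaces. Thus $C$ is an $h$-cobordism of dimension at least $6$.

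By the $s$-cobordism theorem, the product structure on the side boundary extends over $C$. This gives a diffeomorphism $H:Q'\to Q$ with $H(x,0)=x$ for $x\in\partial Q$. The map $x\mapsto H(\widetilde G(x,0))$ extends $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Part \eqref{C1} is Proposition \ref{prop:acyclic}.

For \eqref{C2}, take $\cL=\Z[\pi_1(W)]$. Then the pull-back to $\Sigma\times T^2$ of the universal cover of $W$ has the same integral homology as that universal cover. In particular it is connected and has $H_1=0$. Hence $\pi\times\Z^2\to\pi_1(W)$ is surjective, and its kernel is perfect. A perfect subgroup of $\pi\times\Z^2$ lies in $\pi$, so the kernel is trivial. By Whitehead's theorem, $\Sigma\times T^2\to W$ is a homotopy equivalence.

It follows that $W$ retracts onto $\Sigma\times T^2$. Restricting to $M\times\{\mathrm{pt}\}$ and projecting to $\Sigma$ gives a retraction $\rho:M\to\Sigma$. By \eqref{eqn:sweep}, $\rho\circ h_t$ is a homotopy from the identity to $\phi$ relative to $\partial\Sigma$.

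For \eqref{C3}, let $Q=\Sigma\times[0,1]$ with corners rounded. Let $\psi$ be the diffeomorphism of $\partial Q$ that equals $\phi$ on $\Sigma\times\{1\}$ and the identity elsewhere. Cutting the open book along two opposite pages presents $M$ as $Q\cup_\psi Q$. Each copy of $Q$ deformation retracts onto a page, and all pages are homotopic in $M$. By \eqref{C2}, $W$ is therefore an $h$-cobordism, relative to the boundary, between the two copies of $Q\times T^2$. We have $\dim W\ge6$ and $\Wh(\pi\times\Z^2)=0$, so this $h$-cobordism is a product. This has two consequences: $W$ is diffeomorphic to $\Sigma\times\D^2\times T^2$, and $\psi\times\Id$ extends to a diffeomorphism of $Q\times T^2$.

If $\dim\Sigma=2$, the claim about $\phi$ follows from Theorem \ref{thm:A}. Otherwise $\dim Q\ge 5$. The groups $\pi\times\Z$ and $\pi$ are retracts of $\pi\times\Z^2$, so their Whitehead groups vanish as well. We apply Lemma \ref{lemma:split} first to $Q\times S^1$ and then to $Q$. It shows that $\psi$ extends to a diffeomorphism of $\Sigma\times[0,1]$. This is a pseudo-isotopy from the identity to $\phi$ relative to $\partial\Sigma$.
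\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Since $\Wh(\Z^2)=0$ \cite{BHS}, Theorem \ref{thm:C}\eqref{C3} shows that $\phi$ is pseudo-isotopic to the identity relative to the boundary. On a compact simply connected manifold of dimension at least $5$, pseudo-isotopy relative to the boundary implies isotopy relative to the boundary \cite{Cer}.
\end{proof}

\end{document}
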